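\documentclass[12pt,oneside,reqno]{amsproc}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Complete asymptotics]{Complete asymptotics near a cylindrical singularity of mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study singularities of mean curvature flow modeled on $\R^k\times\Sp^m$, with no genericity assumption. In a full backward neighborhood of the singularity the flow agrees, up to a power of the distance, with exactly one member of a family of flows indexed by symmetric matrices. Unless the singularity is totally degenerate, this gives an expansion of the profile at the singular time to all logarithmic orders.
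\end{abstract}

\maketitle

\section{Introduction}
Let $M_t\subset\R^{n+1}$ be hypersurfaces moving by mean curvature flow (MCF), so that the position vector $\mathbf X$ and the mean curvature vector $\mathbf H$ are related by
\begin{align}
(\partial_t\mathbf X)^\perp=\mathbf H.
\end{align}
This paper concerns the shape of the hypersurface at the moment when a singularity forms.

By Huisken's monotonicity formula \cite{H}, blowups at a singular point are self shrinking. Colding and Minicozzi showed that spheres and cylinders are the only stable singularity models \cite{CM2}, and that a cylindrical blowup is unique \cite{CM3}. The qualitative picture near a cylindrical singularity is now well developed. Bamler and Lai \cite{BL2} proved that it has a mean convex neighborhood. Sun, Wang and Xue \cite{SX,SWX} showed that nondegenerate ones are isolated, and Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} showed that nondegeneracy is generic among flows with spherical and cylindrical singularities. For the hypersurface at the singular time, as far as we know, only the leading term has been found. This was done by Angenent and Vel\'azquez \cite{AV} under rotational symmetry, by Zhou Gang and Shengwen Wang \cite{GW} for nondegenerate singularities modeled on $\Sp^1\times\R^3$, and in \cite{SWX} for all nondegenerate ones. Here we find all the subsequent logarithmic terms, determine which data they depend on, and allow degenerate directions.

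The setting is as follows. Let $n=k+m$ with $k,m\ge1$, and write points as $(x,z)\in\R^k\times\R^{m+1}$. Let $M_t$, $t<0$, be a smooth MCF, properly embedded in a neighborhood of the origin, and let $M_0$ be the set of its limit points as $t\to0$. Put
\begin{align}
y:=\frac{x}{\sqrt{-t}},\qquad \tau:=-\ln(-t).
\end{align}
We assume that $M_t/\sqrt{-t}$ converges to $\R^k\times\Sp^m_{\sqrt{2m}}$, smoothly on compact sets and with multiplicity one. On such sets it is then parametrized by $(y,v(y,\theta,\tau)\theta)$ with $\theta\in\Sp^m$.

Given $0\le r\le k$, let $x'$ and $y'$ be the first $r$ coordinates of $x$ and $y$. For a symmetric $r\times r$ matrix $A$ put
\begin{align}
h_A(y):=y'^TAy'-2\tr A,\qquad h(y):=|y'|^2-2r.
\end{align}
We say that the singularity has \emph{rank} $r$ if, after a rotation of $\R^k$,
\begin{align}\label{normal}
\frac{v^2}{2m}=1+\frac{h(y)}{2\tau}+O(\tau^{-\frac74})\quad\text{uniformly on compact sets.}
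\end{align}
It is \emph{nondegenerate} if $r=k$, which is the generic condition of \cite{GW}. We record what is known.

\begin{thm}\label{known}
Suppose that the flow above is part of a flow in $\R^{n+1}$ with bounded entropy.

\emph{(i) (\cite{SX}, Theorem 1.3 and Corollary 1.4.)} The singularity has rank $r$ for some $0\le r\le k$.

\emph{(ii) (\cite{GW} for $(k,m)=(3,1)$; \cite{SWX}, Theorem 1.1.)} If $r=k$, then near the origin $M_0$ is a graph $\{(x,u_0(x,\theta)\theta)\}$ with
\begin{align}\label{leading}
u_0(x,\theta)=\frac{\sqrt m\,|x|}{\sqrt{-2\ln|x|}}\,(1+o(1)).
\end{align}
\end{thm}

By (i), assuming \eqref{normal} is no restriction for such flows. We will not use (ii). Put
\[
\mu:=\min\Big\{\frac12,\frac1m\Big\}.
\]
Our main result is the following.

\begin{thm}\label{main}
\emph{(A)} For every $r\ge1$ and every symmetric $r\times r$ matrix $Q$ there is a complete MCF $\{|z|=U_Q(x',t)\}$ in $\R^r\times\R^{m+1}$ with a singularity of rank $r$ at $(0,0)$. Near $x'=0$ the function $U_Q$ extends continuously to $t=0$. When $r=0$ we let $Q$ be the empty matrix and $U_Q:=\sqrt{-2mt}$.

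\emph{(B)} Let $M_t$ have a singularity of rank $r$, where $0\le r\le k$. There is a unique $Q$ with the following property. For every $\gamma\in(0,\mu)$ there are $C,\delta>0$ such that
\begin{align}\label{power}
\big|\,|z|^2-U_Q(x',t)^2\big|\le C\big(|x|^2+|t|\big)^{1+\gamma}
\end{align}
for all $t\in[-\delta^2,0]$ and all $(x,z)\in M_t\cap B_\delta(0)$.

\emph{(C)} Let $r\ge1$ and $\gamma\in(0,\mu)$. Near the origin, the part of $M_0$ over $\{x\neq0:|x'|\ge|x|^{1+\gamma}\}$ is a smooth graph $\{(x,u_0(x,\theta)\theta)\}$. Put $\sigma:=-2\ln|x'|$ and $\hat x:=x'/|x'|$. For every $J\ge0$, uniformly as $x\to0$ in this set,
\begin{align}\label{expansion}
\frac{m|x'|^2}{u_0^2}=\sigma+(m-r-3)\ln\sigma+\hat x^TQ\hat x+\sum_{j=1}^J\frac{p_j(\ln\sigma,\hat x,Q)}{\sigma^j}+O(\sigma^{-J-\frac12}).
\end{align}
Here the $p_j$ are polynomials which depend only on $m$ and $r$ and can be computed recursively.
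\end{thm}

In the nondegenerate case (C) covers a whole punctured neighborhood. For the singularities of \cite{GW} its first terms read
\begin{align}
u_0(x,\theta)=\frac{|x|}{\sqrt{\sigma-5\ln\sigma+\hat x^TQ\hat x+o(1)}},\qquad\sigma=-2\ln|x|.
\end{align}
Thus the second term is universal. The third depends on the flow and on the direction, and by (A) every quadratic form occurs there. It determines all the remaining terms. Moreover, by (B), two nondegenerate singularities with the same $Q$ have profiles with ratio $1+O(|x|^{2\gamma})$ for every $\gamma<\mu$, and the dependence of $u_0$ on $\theta$ is of the same relative size.

For $r=0$, and near the degenerate directions outside the sets in (C), we obtain only the upper bound for $|z|$ on $M_0$ contained in \eqref{power}. The number $\mu$ is the spectral gap of the cylinder; we do not prove that it is optimal in \eqref{power}.

Several earlier works are close to ours. For the semilinear heat equation, Fermanian Kammerer and Zaag \cite{FZ} introduced the idea of comparing two exact solutions in order to get past the logarithmic scales, and found that they differ by a symmetric matrix at order $\tau^{-2}$. Nguyen and Zaag \cite{NZ} realized every such matrix by the topological method of \cite{BK,MZ}. Parts (A) and (B) follow this scheme. Bamler and Lai \cite{BL1} showed that a matrix determines an ancient cylindrical flow to all orders in $|\tau|^{-1}$ on sets $|y|\le C\sqrt{\ln|\tau|}$. For the rescaled flow, Sz\'ekelyhidi \cite{Sz} compared degenerate singularities with products of nondegenerate ones and proved exponential decay of the derivatives in the degenerate directions. Choi, Daskalopoulos and Sesum \cite{CDS} proved exponential decay of the angular derivatives for a class of neckpinches, and they also use barriers and shooting.

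In \cite{GW,SWX} the singular time is reached by pseudolocality, which costs a factor $1+o(1)$. We instead expand the arrival time, using the radius as the scale, and use barriers built on the same scale. Both remain valid up to $t=0$.

\section{Construction of the approximate profiles}\label{sec:formal}
We work with the function $w:=|z|^2/(2m)$. For a symmetric matrix $X$, a vector $\nu$ and a positive function $W(x,t)$, define
\begin{align}
\cH(X,\nu):=\tr X-X(\nu,\nu)-\frac{|\nu|^2}{m}-1,\qquad \nu[W]:=\frac{\nabla W}{\sqrt{|\nabla W|^2+2W/m}}.
\end{align}
On a MCF with unit normal $(\nu_x,\nu_z)$, the tangential trace of the Hessian of $w$ is $1+|\nu_x|^2/m$. Hence every smooth $\Phi(x,t)$ satisfies
\begin{align}\label{heat}
\Big(\frac{d}{dt}-\Delta_{M_t}\Big)(w-\Phi)=\cH(\nabla^2\Phi,\nu_x)-\Phi_t.
\end{align}
The same computation shows that $\{w=W\}$ is a MCF exactly when the error
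\[
E:=W_t-\cH(\nabla^2W,\nu[W])
\]
vanishes. With $W$ we also associate
\begin{align}
\xi:=\frac{x}{\sqrt W},\qquad \ell:=-\ln W,\qquad \bar q:=\frac{W}{|t|}-1.
\end{align}

A \emph{profile} of rank $r$ and order $N\in\{4,5,\dots,\infty\}$ is a smooth positive function $W(x',t)$, defined for small $x'$ and small $t<0$, with the following properties.
\begin{itemize}
\item[(P1)] $W+|W_t+1|+|\nabla W|^2/W+|\nabla^2W|\to0$ as $(x',t)\to(0,0)$.
\item[(P2)] On every set $\{|y|\le C\ln\tau\}$, the function $\bar q-h/(2\tau)$ and each of its $(y,\tau)$-derivatives are $O(\tau^{-7/4})$.
\item[(P3)] If $N=\infty$ then $E=0$. Otherwise $|E|\le\ell^{-N}$ near $(0,0)$, and on the sets in (P2) each $(y,\tau)$-derivative of $E$ is $O(\tau^{-N})$.
\end{itemize}
For example, $-t$ is a profile of rank $0$ and order $\infty$. We regard profiles as functions of $x\in\R^k$. Integrating (P1) gives, near $(0,0)$,
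\begin{align}\label{size}
W\ge\frac{|t|}2,\qquad \sqrt W=\sqrt{|t|}+o\big(|x|+\sqrt{|t|}\big).
\end{align}

\begin{prop}\label{formal}
Let $k=r\ge1$. For every symmetric $Q$ and every finite $N\ge4$ there is a profile $W_{Q,N}$ of order $N$, smooth up to $t=0$ for $x\ne0$, such that:

\emph{(i)} $|\xi|^2\le4\ell$ and $|\partial_t^a\nabla^bW_{Q,N}|\le C_{a,b}W_{Q,N}^{1-a-b/2}$.

\emph{(ii)} On every set $\{|y|\le C\ln\tau\}$,
\begin{align}\label{diffQ}
\bar q_{Q,N}-\bar q_{\tilde Q,\tilde N}=-\frac{h_{Q-\tilde Q}(y)}{2\tau^2}+O(\tau^{-\frac52}).
\end{align}

\emph{(iii)} Given $J$, for all large $N$ the function $|x|^2/(2W_{Q,N}(x,0))$ has the expansion on the right side of \eqref{expansion}.
\end{prop}

The idea is that the variables $(y,\tau)$ break down at $t=0$, while $(\xi,\ell)$ do not. In the latter variables $|t|/W$ has an expansion with polynomial coefficients, and the singular time is its zero set.

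\begin{proof}
We seek $W$ as the solution of
\begin{align}\label{implicit}
-t=T(x,W),\qquad T(x,w):=wF\Big(\frac{x}{\sqrt w},-\ln w\Big).
\end{align}
On functions of $(\xi,\ell)$ the operator $w\partial_w$ acts as $\cD:=-\frac12\xi\cdot\nabla-\partial_\ell$. Put $G:=F+\cD F=T_w$ and $V:=\nabla F/G$. Differentiating \eqref{implicit} gives
\begin{align}\label{derW}
\begin{split}
&W_t=-G^{-1},\qquad \nabla W=-\sqrt W\,V,\\
&\nabla^2W=-G^{-1}\big(\nabla^2F-\nabla G\otimes V-V\otimes\nabla G+(\cD G)V\otimes V\big).
\end{split}
\end{align}
Therefore $E=\cE(F)/G$, where, with $\cL_0:=\Delta-\frac12\xi\cdot\nabla+1$,
\begin{align}\label{EF}
\cE(F):=\cL_0F-1-\partial_\ell F+\frac{(G+2\cD G)|V|^2-4\nabla G\cdot V-m\nabla^2F(V,V)}{2+m|V|^2}.
\end{align}

We first solve $\cE(F)=0$ formally. Put $\lambda:=\ln\ell$. Let $\cA$ be the algebra of formal series $\sum_{j\ge0}\ell^{-j}a_j(\xi,\lambda)$ in which $a_0$ is constant and $a_j$ is a polynomial of degree at most $j$ in $\xi$. It is closed under $\nabla$ and $\cD$, and its elements with $a_0\ne0$ are invertible. We look for
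\[
F=1+\sum_{j\ge1}\ell^{-j}\phi_j(\xi,\lambda),\qquad \phi_1=-\tfrac12h(\xi),
\]
where, for $j\ge2$, $\phi_j$ is a polynomial which is even and of degree at most $j$ in $\xi$. Since $\phi_1-\frac12\xi\cdot\nabla\phi_1=r$, the series $G$ and the components of $\nabla F$ lie in $\cA$. Since $\cL_0\phi_1=0$, the series $\cE(F)$ lies in $\cA$ and starts at order $\ell^{-2}$. It is even in $\xi$, and its coefficient of $\ell^{-j}$ involves only $\phi_1,\dots,\phi_j$. The coefficient of $\ell^{-2}$ is $\cL_0\phi_2+r$, which vanishes for $\phi_2=-r$.

The operator $\cL_0$ is diagonalized by Hermite polynomials, and its kernel consists of the $h_A$. Suppose that a sum ending at order $j\ge2$ solves the equation through order $j$. Add to it $\ell^{-j}\varphi$, where $\varphi=h_{A(\lambda)}$ is polynomial in $\lambda$. This does not affect the orders up to $j$ of $\cE$. It changes $\nabla G$ only at order $j+1$, because $\varphi-\frac12\xi\cdot\nabla\varphi$ is independent of $\xi$. So the coefficient of $\ell^{-j-1}$ in $\cE$ changes by $(j-\partial_\lambda-\xi\cdot\nabla)\varphi$, whose component in $\ker\cL_0$ is
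\[
(j-2-\partial_\lambda)\varphi.
\]
On polynomials in $\lambda$ this operator is onto, and for $j\ge3$ it is bijective. We choose $\varphi$ to remove the kernel component of that coefficient. We remove the rest by adding $\ell^{-j-1}\psi$, where $\psi$ is even, has degree at most $j+1$ and has no kernel component. This completes the induction.

The only choice occurs at $j=2$. For $F=1-h/(2\ell)-r/\ell^2$ we have, as formal series,
\[
G=1+\frac r\ell+\cdots,\qquad \nabla G=-\frac{\xi}{\ell^2},\qquad V=-\frac{\xi}{\ell G},\qquad \nabla^2F=-\frac I\ell,
\]
and $\cD G$ starts at order $\ell^{-2}$. The coefficient of $\ell^{-3}$ in \eqref{EF} is therefore $-2r+\frac c2|\xi|^2$, where $c:=m-r-4$. So $\partial_\lambda\varphi=\frac c2h$, and
\begin{align}\label{phi2}
\phi_2=-r+\tfrac12\big(c\lambda h+h_S\big)
\end{align}
with an arbitrary symmetric matrix $S$. We take $S:=Q-(r+\ln2)I$. All the $\phi_j$ are then polynomial in $Q$.

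From now on $F$ is the sum truncated at $j=2N$, considered on $\{|\xi|^2\le4\ell\}$. There a term $\ell^{-j}a_j$ of $\cA$ is $O(\ell^{-j/2}\lambda^C)$. Hence $F=1-|\xi|^2/(2\ell)+o(1)$ and $G=1+o(1)$ as $\ell\to\infty$. The product $(2G^2+m|\nabla F|^2)\cE(F)$ is a finite sum in $\cA$ with no terms of order at most $2N$. Thus $\cE(F)$ and its derivatives are $o(\ell^{-N})$.

For fixed $x$, the function $T(x,\cdot)$ is increasing on the interval of small $w$ with $|x|^2\le4w|\ln w|$. At the left endpoint it is negative if $x\neq0$, and it tends to $0$ if $x=0$. For each fixed small $w$ it exceeds $w/2$ once $x$ is small. So \eqref{implicit} defines a smooth function $W=W_{Q,N}$ for small $(x,t)\neq(0,0)$ with $t\le0$, and $W\to0$ at the origin. Now (P1) follows from \eqref{derW}. So does (i), because $\nabla_x$ and $\partial_t$ act on functions of $(\xi,\ell)$ as $W^{-1/2}(\nabla-V\cD)$ and $-(GW)^{-1}\cD$.

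The two sets of variables are related by
\[
1+\bar q=F^{-1},\qquad y=\xi F^{-1/2},\qquad \tau=\ell-\ln F.
\]
If $|y|\le C\ln\tau$, then $|\xi|\le2|y|$ and $\ell\ge\tau/2$ by \eqref{size}. Hence this change of variables differs from the identity by $O(\tau^{-1}(\ln\tau)^C)$, with all derivatives. This gives (P2) and (P3). On the same sets the functions $F$ belonging to $(Q,N)$ and $(\tilde Q,\tilde N)$ differ by $h_{Q-\tilde Q}/(2\ell^2)+O(\ell^{-3}\lambda^C)$, and $T_w=1+O(\ell^{-1}\lambda^C)$. The mean value theorem in $w$ gives (ii).

Finally let $t=0$, so that $F=0$. Put $Z:=|x|^2/(2W)$ and $\zeta:=Z/\ell\le2$, so that $\xi=\sqrt{2\zeta\ell}\,\hat x$. Since the $\phi_j$ are even, the equation $F=0$ and the definition of $\ell$ become
\begin{align*}
\zeta&=1+\frac{r+\zeta(c\lambda+\hat x^TS\hat x)}{\ell}+\sum_{i=2}^{2N}\frac{b_i(\zeta,\lambda,\hat x,Q)}{\ell^i},\\
\ell&=\sigma+\ln(2\zeta\ell).
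\end{align*}
Here $b_i$ is a polynomial, which by the degree bound is independent of $N$ for $N\ge i$. Thus $(\zeta,\ell/\sigma)$ tends to $(1,1)$, and is a fixed point of a map whose Lipschitz constant near $(1,1)$ is $O(\sigma^{-1}(\ln\sigma)^C)$. We iterate this map from $(1,1)$ and use Taylor's formula. This expands $Z=\zeta\ell$ to any order in powers of $\sigma^{-1}$, with coefficients which are polynomial in $(\ln\sigma,\hat x,Q)$ and are independent of $N$ for large $N$. The first terms are
\begin{align*}
Z&=\ell+c\ln\ell+r+\hat x^TS\hat x+o(1)\\
&=\sigma+(c+1)\ln\sigma+\ln2+r+\hat x^TS\hat x+o(1).
\end{align*}
By the definitions of $c$ and $S$ this proves (iii).
\end{proof}

\section{Propagation of estimates to the singular time}\label{sec:barrier}
In this section we show that an estimate for $w-W$ on a bounded set of $y$ spreads to a fixed neighborhood of the singularity.

Comparison with shrinking spheres shows that, near the origin and for $t'<t$,
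\begin{align}\label{spheres}
\text{each point of $M_t$ is within distance $\sqrt{2n(t-t')}$ of $M_{t'}$.}
\end{align}
Take $t'=-\delta_0^2/(100n)$ with $\delta_0$ small. Then $|z|\le\delta_0/5$ on $M_{t'}\cap B_{3\delta_0}(0)$, so for $t\in[t',0)$ the flow avoids $\{|x|\le\delta_0,\ |z|=\delta_0\}$. We keep only the part with $|x|,|z|<\delta_0$. Hence we may assume that all our flows are properly embedded in $\{|x|<\delta_0\}$ and satisfy $|z|\le1$. We do not assume that they are graphs. An inequality for $w$ on a set of $(x,t)$ is meant at all points of the flow over that set.

Given a profile $W$ of order $N$, put $\omega_*(s):=s^{2-N}$ if $N<\infty$. If $N=\infty$, put $\omega_*(s):=e^{-\gamma s}$ with any fixed $\gamma\in(0,\mu)$. A \emph{weight} is a function
\begin{align}\label{weight}
\omega(s)=K\big(\omega_*(s)+\epsilon s^{-\frac74}\big),\qquad K\ge1,\quad 0\le\epsilon\le1.
\end{align}
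It will be important that \emph{the constants below do not depend on $K$ or $\epsilon$}. We write $\langle\xi\rangle:=\sqrt{1+|\xi|^2}$.

\begin{lem}\label{extend}
There is $R=R(n)$ such that the following holds for every profile $W$ and all $\delta>0$ which are small in terms of $W$, $\omega_*$ and $\delta_0$. Let $\omega$ be a weight. Let $M_t$ be a MCF on an interval $I$ of negative times starting at $t_0\ge-\delta^2/R^2$, such that $|w-W|\le|t|\omega(\tau)$ for $|y|\le R$ and $t\in I$. If
\begin{align}\label{outer}
|w-W|\le CW\langle\xi\rangle^{16}\omega(\ell)\quad\text{for }|x|\le\delta
\end{align}
holds at $t=t_0$ with $C=C_0$, then it holds on $I$ with $C=C(C_0,\delta,n)$.
\end{lem}

\begin{lem}\label{sharp}
Let $W$ have order $\infty$. Suppose that $w-W=O(|t|^{1+\gamma})$ as $t\to0$ on every bounded set of $y$, for every $\gamma\in(0,\mu)$. Then for every $\gamma\in(0,\mu)$ we have $|w-W|\le C(|x|^2+|t|)^{1+\gamma}$ near $(0,0)$. Moreover $w/W\to1$ as $(x,t)\to(0,0)$ in $\{W\ge|x|^{2+2\gamma}\}$.
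\end{lem}

The reason behind both lemmas is that for large $|\xi|$ the equation is close to $w_t=-1$. A function containing a negative power of $W$ then increases fast enough in time to be a barrier for $w-W$.

We first derive the inequality which makes this precise. Let $\eta>0$ be small, and let
\[
\mathcal O:=\{R\sqrt{|t|}\le|x|\le\delta\}.
\]
If $\delta$ is small, then in $\mathcal O$ we have $|W_t+1|+|\nabla W|/\sqrt W+|\nabla^2W|\le\eta$, and $|\xi|\ge R/2$ by \eqref{size}. Let $\Psi$ be a sum of functions $|x|^pW^{-\beta}g(\ell)$, where $g>0$ and $|g'|,|g''|\le g$. If $R$ is large in terms of $\eta$ and the exponents, and then $\delta$ is small, direct differentiation gives
\begin{align}\label{slow}
\sqrt W|\nabla\Psi|+W|\nabla^2\Psi|\le\eta\Psi\quad\text{in }\mathcal O.
\end{align}

Suppose that $|w-W|<\Psi$ on the parabolic boundary of $\mathcal O$, but not everywhere in $\mathcal O$. At a first point of equality we have $w=\Phi$, where $\Phi=W+\Psi$ or $\Phi=W-\Psi$. In both cases \eqref{heat} gives
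\[
\Psi_t\le|E|+C_n|\nabla^2\Psi|+\big|\cH(\nabla^2W,\nu_x)-\cH(\nabla^2W,\nu[W])\big|.
\]
The last term is always at most $2\eta+1/m\le2$. If $\Psi\le W/2$, then $M_t$ is tangent to $\{w=\Phi\}$ at this point, so $\nu_x=\pm\nu[\Phi]$. Since $\nu[\Phi]$ is a Lipschitz function of $\nabla\Phi/\sqrt\Phi$, the last term is then at most $C_n(|\nabla\Psi|W^{-1/2}+|\nabla W|\Psi W^{-3/2})$. Hence at the touching point
\begin{align}\label{touch}
\Psi_t\le|E|+C_n\eta\frac\Psi W+2\cdot 1_{\{\Psi>W/2\}}.
\end{align}

\begin{proof}[Proof of Lemma \ref{extend}]
For small $\delta$, every weight satisfies $|\omega'|,|\omega''|\le\omega$ and $\omega(\ell)\ge\max\{W,|E|\}$ when $|x|\le\delta$ and $|t|\le\delta^2$. Fix $\eta\le1/12$ with $C_n\eta\le1/2$, and put
\[
\Psi:=C_1W|\xi|^{16}\omega(\ell)=C_1|x|^{16}W^{-7}\omega(\ell).
\]
Choose $R\ge2$ so that \eqref{slow} holds.

For $|y|\le R$ we have $W/|t|\in[1/2,2]$, so $\omega(\ell)$ and $\omega(\tau)$ are comparable, and \eqref{outer} holds by assumption. For $|x|=\delta$ we have $|w-W|\le1$ and $\Psi\ge C_1\delta^{16}$. So if $C_1=C_1(C_0,\delta,n)\geq2$ is large, then $|w-W|<\Psi$ on the parabolic boundary of $\mathcal O\cap\{t\in I\}$. Inside this set,
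\[
\Psi_t=-W_t\Big(7+\frac{\omega'}{\omega}\Big)\frac\Psi W\ge\frac{11}2\frac\Psi W,
\]
while the right side of \eqref{touch} is at most $(\frac12+\frac12+4)\Psi/W$. So there is no touching point.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sharp}]
Choose $\beta>0$ with $\gamma+\beta<\mu$. Let $\Psi:=\Psi_1+\Psi_2$, where
\[
\Psi_1:=C_1|x|^{2+2\gamma+4\beta}W^{-\beta},\qquad \Psi_2:=W\Big(\frac{4\Psi_1}{W}\Big)^{10}.
\]
If $\Psi>W/2$ then $\Psi_2>W/4$, since $\Psi_1>W/4$ implies $\Psi_2>W$. So the right side of \eqref{touch} is at most $(C_n\eta\Psi+8\Psi_2)/W$. On the other hand
\[
\Psi_t\ge(1-\eta)\frac{\beta\Psi_1+9\Psi_2}{W}.
\]
Thus \eqref{touch} fails if $\eta$ is small in terms of $\beta$. This fixes $R$ and $\delta$, independently of $C_1$.

The parabolic boundary of $\mathcal O$ consists of $\{|x|=\delta\}$ and $\{|y|=R\}$, and on the latter $\Psi_1$ is comparable to $C_1|t|^{1+\gamma+\beta}$. So for large $C_1$ we obtain $|w-W|<\Psi$ in $\mathcal O$. Where $W\ge|x|^{2+2\gamma}$ we have
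\[
\Psi_1\le C_1|x|^{2+2\gamma+\beta}=o(W),
\]
and therefore $\Psi_2\le\Psi_1$ near the origin. With the assumption for $|y|\le R$, this proves both assertions in $\{W\ge|x|^{2+2\gamma}\}$.

Now let $(x,z)\in M_t$ with $W(x,t)<a^2$, where $a:=|x|^{1+\gamma}$. Put $t':=t-4a^2$, so that $4a^2\le|t'|\le6a^2$. By \eqref{spheres} there is $(\tilde x,\tilde z)\in M_{t'}$ within distance $\sqrt{8n}\,a=o(|x|)$ of $(x,z)$. By \eqref{size} and (P1),
\[
|\tilde x|^{2+2\gamma}\le2a^2\le W(\tilde x,t')\le Ca^2.
\]
The case already proved gives $|\tilde z|\le Ca$. Hence $|z|\le Ca$, and $|w-W|\le Ca^2$.
\end{proof}

The next lemma turns such bounds into smooth estimates.

\begin{lem}\label{graph}
Let $M_t$ have a cylindrical singularity as in the introduction, and let $W$ be a profile. Let $\Lambda(\ell)$ be $\ell^{1/10}$, or $e^{\kappa\ell}$ with $0<\kappa<\frac12$. Suppose that $w/W\to1$ as $(x,t)\to(0,0)$ in $\{|\xi|\le\Lambda(\ell)\}$. Then near $(0,0)$, over $\{|\xi|\le\frac12\Lambda(\ell)\}$, the flow is a single graph $w=w(x,\theta,t)$, and
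\begin{align}\label{derivs}
|\partial_t^a\nabla_x^b\nabla_\theta^cw|\le C_{a,b,c}W^{1-a-b/2}.
\end{align}
\end{lem}

\begin{proof}
Over $\mathcal R:=\{|x|\le\sqrt W\Lambda(\ell)\}$ and near $(0,0)$, the flow avoids $\{z=0\}$. The function $\sqrt W\Lambda(\ell)$ increases with $W$, and $W_t<0$. So a point $(x,t)\in\mathcal R$ can be joined within $\mathcal R$ to a point with $x=0$: first decrease the time to $\min\{t,-|x|^2\}$, then move $x$ to $0$. Along this path the mod $2$ intersection number of $M_t$ with the segment $\{(x,s\theta):0\le s\le2\}$ is constant, and at $x=0$ it is $1$. Hence $M_t$ meets every such segment over $\mathcal R$.

Take any sequence $(x_i,t_i)\to(0,0)$ with $|\xi|\le\frac12\Lambda(\ell)$, and put
\[
W_i:=W(x_i,t_i),\qquad M^i_s:=W_i^{-1/2}\big(M_{t_i+W_is}-(x_i,0)\big),\qquad s\le0.
\]
By (P1), $W/W_i\to1-s$ locally uniformly in the new coordinates. So each compact set of the new $(x,s)$ corresponds, for large $i$, to a subset of $\mathcal R$. Over it $M^i_s$ lies arbitrarily close to the cylinder $\Sigma_s:=\{|z|^2=2m(1-s)\}$.

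The Gaussian density at $(0,0)$ is that of a cylinder, which is at most $\sqrt{2\pi/e}<1.6$, see \cite{St}. By the localized monotonicity formula \cite{E}, the Gaussian ratios at all nearby centers and all small scales are at most $1.9$. By Brakke's compactness theorem \cite{I}, a subsequence of $M^i_s$ converges to an integral Brakke flow supported in $\Sigma_s$. By the constancy theorem it is an integer multiple of $\Sigma_s$ for almost every $s$. The bound on the Gaussian ratios makes this integer at most $1$. It is at least $1$, because the radial projection of $M_s^i$ covers $\Sigma_s$ over compact sets.

White's local regularity theorem \cite{W} now shows that the convergence is smooth, with multiplicity one, on compact subsets of $\R^{n+1}\times(-\infty,0]$. Since the sequence was arbitrary, near $(0,0)$ the flow is a graph which is $C^2$-close to a shrinking cylinder at the scale $\sqrt W$. Interior estimates give \eqref{derivs}.
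\end{proof}

\section{Estimates for the rescaled flow}\label{sec:inner}
We next obtain the estimates on bounded sets of $y$ which Section \ref{sec:barrier} requires. A graph $|z|=u(x,\theta,t)$ moves by MCF when
\begin{align}\label{ueq}
u_t=\Delta_xu+\frac{\Delta_\theta u}{u^2}-\frac mu-\frac{\nabla^2u(Y,Y)+u^{-3}|\nabla_\theta u|^2}{1+|\nabla_xu|^2+u^{-2}|\nabla_\theta u|^2},
\end{align}
where $Y:=\nabla_xu+u^{-2}\nabla_\theta u$ and $\nabla^2$ is the Hessian on $\R^k\times\Sp^m$. Hence $q(y,\theta,\tau):=w/|t|-1$ satisfies
\begin{align}
q_\tau=\cL q+\cN(q,\nabla q,\nabla^2q),\qquad \cL:=\Delta_y-\frac12y\cdot\nabla_y+\frac1{2m}\Delta_\theta+1.
\end{align}
Here $\cN$ is smooth and vanishes to second order, and its quadratic part is
\begin{align}\label{quad}
-\frac12|\nabla_yq|^2-\frac1{2m}\big(q\Delta_\theta q+|\nabla_\theta q|^2\big).
\end{align}
The function $\bar q$ of a profile satisfies the same equation with $E$ added on the right. The linearization of \eqref{quad} at $h/(2\tau)$ is $\tau^{-1}\cB$, where
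\[
\cB:=-y'\cdot\nabla_{y'}-\frac{h}{4m}\Delta_\theta.
\]

Let $\|\cdot\|$ be the norm of $L^2(e^{-|y|^2/4}dy\,d\theta)$. In this space $\cL$ is self-adjoint, with eigenvalues $1-\frac a2-\frac{b(b+m-1)}{2m}$ for integers $a,b\ge0$. The positive ones are at least $\frac12$, and the negative ones are at most $-\mu$. We write $f=f_++f_0+f_-$ for the corresponding decomposition. The kernel is spanned by the functions $y_iy_j-2\delta_{ij}$ and $y_i\theta_l$. We have
\begin{align}\label{Bker}
\big(\cB(y_iy_j-2\delta_{ij})\big)_0=-\kappa_{ij}(y_iy_j-2\delta_{ij}),\qquad \big(\cB(y_i\theta_l)\big)_0=0,
\end{align}
where $\kappa_{ij}:=1_{\{i\le r\}}+1_{\{j\le r\}}$. For the second identity, use that $\Delta_\theta\theta_l=-m\theta_l$, and that the linear Hermite component of $hy_i$ is $4y_i$ for $i\le r$ and $0$ for $i>r$. Thus $\varphi\mapsto-(\cB\varphi)_0$ is symmetric on $\ker\cL$, with eigenvalues in $\{0,1,2\}$. Its eigenspace for $2$ consists of the $h_A$. Also, integration by parts against the finitely many eigenfunctions involved gives
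\begin{align}\label{Bbd}
\|(\cB f)_+\|+\|(\cB f)_0\|\le C\|f\|.
\end{align}

Fix a smooth cutoff function $\chi$ which is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Given a flow and a profile, define
\[
d:=q-\bar q=\frac{w-W}{|t|},\qquad \chi_\tau(y):=\chi\Big(\frac{|y|}{\ln\tau}\Big),\qquad f:=\chi_\tau d.
\]
The goal of this section is the following result.

\begin{prop}\label{decay}
Let $M_t$ have a singularity of rank $r$, and let $W$ be a profile of rank $r$. Then $\|\tau^2f-h_A\|\to0$ for some symmetric $r\times r$ matrix $A$. If $h_A=0$, then near $(0,0)$
\begin{align}\label{concl}
|w-W|\le CW\langle\xi\rangle^{16}\omega_*(\ell).
\end{align}
\end{prop}

We begin with the equation for $f$. From now on $R$ is the constant of Lemma \ref{extend}.

\begin{lem}\label{inner}
Let $\omega$ be a weight. Suppose that, for $|y|\le4\ln\tau$ and $\tau$ in an interval starting at a large $\tau_0$, the flow is a graph, each derivative of $q$ is bounded by a power of $\ln\tau$, and
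\[
|d|\le C\min\{\tau^{-\frac53},\ \langle y\rangle^{16}\omega(\tau)\}.
\]
Then for $\tau\ge\tau_0+1$ in this interval,
\begin{align}\label{feq}
f_\tau=\cL f+\tau^{-1}\cB f+g,\qquad \|g\|\le C\tau^{-\frac43}\omega,\qquad \|\cB f\|\le C\tau^{\frac13}\omega.
\end{align}
Moreover there is $\alpha=\alpha(n)>0$ such that, at each such time,
\begin{align}\label{sup}
\|f\|\le C\tau^{-\frac15}\omega\quad\text{implies}\quad\sup_{|y|\le R}|d|\le C'\tau^{-\alpha}\omega.
\end{align}
If $\|d(\cdot,\tau_0)\|_{C^3}\le C\omega(\tau_0)$, the conclusions hold from $\tau_0$ on. The constants do not depend on $\tau_0$.
\end{lem}

\begin{proof}
By interpolation, each derivative of $d$ is $O(\tau^{-3/2})$ for $|y|\le3\ln\tau$. By (P2), both $q$ and $\bar q$ then equal $h/(2\tau)+O(\tau^{-3/2})$ there, with their derivatives. Subtracting their equations gives
\[
d_\tau=\cL d+\tau^{-1}\cB d+\sum_{i=0}^2c_i*\nabla^id-E,
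\]
where the tensors $c_i$ and their first derivatives are $O(\tau^{-3/2})$. By (P3), $E$ and its first derivatives are $O(\tau^{-2}\omega)$.

The drift has size $O(\ln\tau)$, so we apply the Schauder estimates on parabolic cylinders of radius $1/\ln\tau$. In the last case of the lemma we use their version up to the initial time. We obtain
\[
\|d\|_{C^2(\{|y|\le2\ln\tau\})}\le C(\ln\tau)^{18}\omega.
\]
The terms containing derivatives of $\chi_\tau$ are supported in $\{|y|\ge\ln\tau\}$, whose Gaussian measure decays faster than any power of $\tau$. This proves \eqref{feq}. The inequality
\[
\sup_{|y|\le R}|f|\le C\|f\|^{\frac2{n+2}}\|f\|_{C^1}^{\frac n{n+2}}
\]
gives \eqref{sup}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
Fix a large $\tau_0$. For $0<\epsilon\le1$ put
\[
K_\epsilon:=1+\sup_{\tau\ge\tau_0,\ |y|\le R}\frac{|d|}{\omega_*(\tau)+\epsilon\tau^{-7/4}}.
\]
This is finite by \eqref{normal} and (P2). Let $\omega$ be the weight \eqref{weight} with $K=K_\epsilon$. Since $\omega\ge\omega_*$, the estimate \eqref{outer} holds at the fixed time $t_0=-e^{-\tau_0}$ with a constant independent of $\epsilon$. By Lemma \ref{extend} the same is true for all $t\in[t_0,0)$.

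The case $\epsilon=1$ gives $|w/W-1|\le C\langle\xi\rangle^{16}\ell^{-7/4}$. So Lemma \ref{graph} applies with $\Lambda=\ell^{1/10}$, and $|d|\le C\tau^{-5/3}$ for $|y|\le4\ln\tau$. Hence \eqref{feq} and \eqref{sup} hold for every $\epsilon$ and all $\tau\ge\tau_1$, where $\tau_1$ and the constants are independent of $\epsilon$.

Since $\|f\|$ is bounded, Duhamel's formula gives
\begin{align*}
\|f_+(\tau)\|&\le C\int_\tau^\infty e^{-\frac12(s-\tau)}s^{-\frac23}\omega(s)\,ds\le C\tau^{-\frac23}\omega(\tau),\\
\|f_-(\tau)\|&\le Ce^{-\mu\tau}+C\int_{\tau_1}^\tau e^{-\mu(\tau-s)}s^{-\frac23}\omega(s)\,ds\le C\tau^{-\frac23}\omega(\tau).
\end{align*}
Here the two terms of \eqref{weight} are estimated separately, and for $N=\infty$ we used $\gamma<\mu$.

For $\kappa\in\{0,1,2\}$ let $a_\kappa$ be the component of $f_0$ in the eigenspace for $\kappa$ described after \eqref{Bker}. By \eqref{Bbd}, \eqref{feq} and the last two estimates,
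\[
\Big\|\frac{d}{d\tau}(\tau^\kappa a_\kappa)\Big\|\le C\tau^{\kappa-\frac43}\omega.
\]
The function $\tau^{7/4}\omega$ is nonincreasing for large $\tau$, and $2-\frac43-\frac74<-1$. Hence $\tau^\kappa a_\kappa$ has a limit $a_\kappa^\infty$, and
\[
\|a_\kappa-\tau^{-\kappa}a^\infty_\kappa\|\le C\tau^{-\frac13}\omega.
\]
Since $\|f\|=O(\tau^{-5/3})$, we have $a_0^\infty=a_1^\infty=0$. Writing $a_2^\infty=h_A$, we arrive at
\begin{align}\label{fA}
\|f-\tau^{-2}h_A\|\le C\tau^{-\frac13}\omega.
\end{align}
For $\epsilon=1$ the right side is $O(\tau^{-25/12})$, which proves the first assertion.

If $h_A=0$, then \eqref{fA} and \eqref{sup} give $\sup_{|y|\le R}|d|\le\frac12\omega$ for $\tau\ge\tau_2$, with $\tau_2$ independent of $\epsilon$. Therefore
\[
K_\epsilon\le1+\sup_{\tau_0\le\tau\le\tau_2,\ |y|\le R}\frac{|d|}{\omega_*}+\frac12K_\epsilon.
\]
So $K_\epsilon$ is bounded. Letting $\epsilon\to0$ in \eqref{outer} gives \eqref{concl}.
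\end{proof}

\section{Construction of the model flows}\label{sec:models}
We now correct the profiles of Section \ref{sec:formal} to exact solutions.

\begin{prop}\label{models}
Let $k=r\ge1$ and let $Q$ be symmetric. There is a profile $W_Q$ of order $\infty$, periodic in $x$, such that $\{w=W_Q\}$ is a complete MCF. It is smooth up to $t=0$ for small $x\ne0$. For every $N\ge11$, near $(0,0)$,
\begin{align}\label{close}
\Big|\frac{W_Q}{W_{Q,N}}-1\Big|\le C_N\langle\xi\rangle^{16}\ell^{2-N}\le C_N'\ell^{10-N},
\end{align}
where $\xi$ and $\ell$ are those of $W_{Q,N}$.
\end{prop}

Relative to a fast polynomial rate of decay, the neutral modes behave like unstable ones. As in \cite{NZ}, we control both by the choice of initial data.

\begin{proof}
Let $W:=W_{Q,11}$, $\omega(\tau):=\tau^{-9}$ and $\varrho(\tau):=\tau^{-1/5}\omega(\tau)$. Fix $\delta<1/8$ as in Lemma \ref{extend}, so small that $W$ is defined and at most $1/(4m)$ for $|x|\le3\delta$ and $|t|\le\delta^2$. In this proof all functions are independent of $\theta$. So $Pf:=f_++f_0$ is the projection onto the space $X$ of polynomials in $y$ of degree at most $2$.

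Let $\tau_0$ be large and $t_0:=-e^{-\tau_0}$. The map $\tilde b\mapsto P(\chi_{\tau_0}^2\tilde b)$ is close to the identity of $X$. For $b$ in the closed unit ball of $X$, let $\tilde b$ be its preimage. On the torus $\R^r/\mathbb Z^r$ take the initial datum
\[
w(x,t_0):=\chi\Big(\frac{|x|}\delta\Big)W(x,t_0)+\frac{1-\chi(|x|/\delta)}{4m}+|t_0|\varrho(\tau_0)\chi_{\tau_0}(y)\tilde b(y).
\]
Then
\[
Pf(\tau_0)=\varrho(\tau_0)b,\qquad \|f_-(\tau_0)\|\le\tau_0^{-10},\qquad \|d(\cdot,\tau_0)\|_{C^3(\{|y|\le4\ln\tau_0\})}<\omega(\tau_0).
\]
Solve \eqref{ueq} for $u=\sqrt{2mw}$. The maximum principle gives $u\le1$, and it bounds $\nabla u$ as long as $u$ is bounded away from $0$. So the solution exists, and depends continuously on $b$, until $\min u$ tends to $0$.

Let $\tau_1(b)\in[\tau_0,\infty]$ be the supremum of the times up to which the solution exists and satisfies
\begin{align}\label{boot}
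\sup_{|y|\le R}|d|\le\omega,\qquad \|Pf\|\le\varrho.
\end{align}
We derive estimates up to this time, with constants independent of $\tau_0$ and $b$. Lemma \ref{extend} and $|\xi|^2\le4\ell$ give
\begin{align}\label{apriori}
|w/W-1|\le C\langle\xi\rangle^{16}\ell^{-9}\le C\ell^{-1}\quad\text{for }|x|\le\delta.
\end{align}
Hence $w/W\in[1/2,2]$ on a fixed ball $\{|x|\le\delta'\}$. Outside this ball, \eqref{spheres} bounds $u$ from below by a positive constant once $\tau_0$ is large. So the solution continues past $\tau_1(b)$ if that time is finite.

The bounds \eqref{derivs} hold for $|x|\le\delta'/2$. Indeed, write $z=(z_0,\hat z)$. On a backward parabolic cylinder of radius comparable to $\sqrt W$, a piece of the flow is the Euclidean graph $z_0=\sqrt{u^2-|\hat z|^2}$, of height at most $C\sqrt W$. If the cylinder does not reach $t_0$, the interior gradient estimate in terms of the height \cite{CM1} bounds the gradient. If it does, we use the local estimate in terms of the initial gradient \cite{EH}, together with Proposition \ref{formal}(i). In both cases the higher derivatives are bounded by the standard estimates for uniformly parabolic quasilinear equations.

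So Lemma \ref{inner} applies from $\tau_0$ on. Duhamel's formula gives $\|f_-\|\le C\tau^{-2/3}\omega=o(\varrho)$. Thus $\|f\|\le2\varrho$, and by \eqref{sup} the first inequality in \eqref{boot} is strict if $\tau_0$ is large. Consequently $\|Pf\|=\varrho$ at $\tau_1(b)$ if that time is finite. At any time $\tau\le\tau_1(b)$ with $\|Pf\|=\varrho$, we find from \eqref{Bker}, \eqref{Bbd} and \eqref{feq} that
\begin{align*}
\frac12\frac d{d\tau}\|Pf\|^2&\ge\frac12\|f_+\|^2-\frac2\tau\|f_0\|^2-\frac{C\varrho}\tau\big(\|f_+\|+\|f_-\|\big)-C\tau^{-\frac43}\omega\varrho\\
&\ge-\frac{3}{\tau}\varrho^2>\frac12\frac d{d\tau}\varrho^2.
\end{align*}
So $\|Pf\|$ crosses $\varrho$ transversally.

If $\tau_1(b)$ were finite for all $b$, it would therefore be continuous in $b$, and equal to $\tau_0$ when $\|b\|=1$. Then $b\mapsto Pf(\tau_1(b))/\varrho(\tau_1(b))$ would retract the unit ball of $X$ onto its boundary, which is impossible. We choose $b$ with $\tau_1(b)=\infty$ and call the solution $W_Q$.

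The estimate \eqref{apriori} is \eqref{close} for $N=11$. Interpolating between it and \eqref{derivs} shows that $W_Q$ inherits (P1) and (P2) from $W$, and \eqref{derivs} gives the smoothness up to $t=0$. In particular the flow has a singularity of rank $r$. Finally, apply Proposition \ref{decay} to this flow and the profile $W_{Q,N}$. By \eqref{apriori} and \eqref{diffQ} we have $\|f\|=O(\tau^{-5/2})$. So $A=0$, and \eqref{concl} gives \eqref{close}.
\end{proof}

\section{Proof of the main theorem}
It remains to combine the preceding results.

\begin{proof}[Proof of Theorem \ref{main}]
Part (A) is Proposition \ref{models}, with $U_Q:=\sqrt{2mW_Q}$. For $r=0$ put $W_Q:=-t$. For $r\geq1$, Proposition \ref{formal}(iii) and \eqref{close} with large $N$ show that \eqref{expansion} holds with $U_Q(x',0)$ in place of $u_0$.

Now let $M_t$ have a singularity of rank $r$. We first determine $Q$. If $r\ge1$, apply Proposition \ref{decay} with the profile $W_0$ belonging to the zero matrix, and let $A$ be the resulting matrix. By \eqref{diffQ} and \eqref{close}, replacing $W_0$ by $W_Q$ changes the limit of $\tau^2f$ from $h_A$ to $h_A+\frac12h_Q$. We take $Q:=-2A$, so that the limit vanishes. If $r=0$ it vanishes automatically.

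Hence \eqref{concl} holds for $W=W_Q$ and $\omega_*(\ell)=e^{-\gamma\ell}$, for every $\gamma\in(0,\mu)$. On bounded sets of $y$ this says that $w-W_Q=O(|t|^{1+\gamma})$. Lemma \ref{sharp} now gives \eqref{power} for $t<0$, and the case $t=0$ follows by taking limits.

To prove (C), fix $\gamma<\tilde\gamma<\mu$. By Lemma \ref{sharp}, $w/W_Q\to1$ in
\[
\{W_Q\ge|x|^{2+2\tilde\gamma}\}=\{|\xi|\le e^{\kappa\ell}\},\qquad \kappa:=\frac{\tilde\gamma}{2+2\tilde\gamma}.
\]
By Lemma \ref{graph}, the flow is a graph satisfying \eqref{derivs} over $\{W_Q\ge(2|x|)^{2+2\tilde\gamma}\}$. If $(x,t)$ is small and $|x'|>\frac12|x|^{1+\gamma}$, then
\[
W_Q(x',t)\ge W_Q(x',0)\ge\frac{|x'|^2}{4\sigma}\ge(2|x|)^{2+2\tilde\gamma}.
\]
So over this open set of $x$ the graphs converge smoothly as $t\to0$, and $M_0$ is the graph of a function $u_0$. By \eqref{power} with the exponent $\tilde\gamma$,
\[
\Big|\frac{u_0(x,\theta)^2}{U_Q(x',0)^2}-1\Big|\le\frac{C\sigma|x|^{2+2\tilde\gamma}}{|x'|^2}\le C\sigma|x'|^{\frac{2(\tilde\gamma-\gamma)}{1+\gamma}}.
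\]
The right side decays faster than every power of $\sigma$. Therefore $u_0$ has the same expansion as $U_Q(\cdot,0)$, which is \eqref{expansion}.

Finally, suppose that $r\geq1$ and that \eqref{power} also holds for a matrix $\tilde Q$. The last estimate then holds with $\tilde Q$ in place of $Q$, and so does \eqref{expansion}. Comparing the constant terms gives $\hat x^TQ\hat x=\hat x^T\tilde Q\hat x$ for all unit vectors $\hat x\in\R^r$. Hence $\tilde Q=Q$.
\end{proof}

\begin{thebibliography}{SWX}
\bibitem[AV]{AV} S. Angenent and J. Vel\'azquez, \emph{Degenerate neckpinches in mean curvature flow}, J. Reine Angew. Math. 482 (1997).
\bibitem[BL1]{BL1} R. Bamler and Y. Lai, \emph{The PDE-ODI principle and cylindrical mean curvature flows}, arXiv:2512.25050.
\bibitem[BL2]{BL2} R. Bamler and Y. Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.
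\bibitem[BK]{BK} J. Bricmont and A. Kupiainen, \emph{Universality in blow-up for nonlinear heat equations}, Nonlinearity 7 (1994).
\bibitem[CDS]{CDS} K. Choi, P. Daskalopoulos and N. Sesum, \emph{Formation and structural stability of nondegenerate neckpinches}, arXiv:2609.08112.
\bibitem[CM1]{CM1} T. Colding and W. Minicozzi, \emph{Sharp estimates for mean curvature flow of graphs}, J. Reine Angew. Math. 574 (2004).
\bibitem[CM2]{CM2} T. Colding and W. Minicozzi, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012).
\bibitem[CM3]{CM3} T. Colding and W. Minicozzi, \emph{Uniqueness of blowups and {\L}ojasiewicz inequalities}, Ann. of Math. 182 (2015).
\bibitem[DHS]{DHS} J. Daniels-Holgate, O. Hershkovits and G. Sz\'ekelyhidi, \emph{Generic mean curvature flow has finitely many singularities}, arXiv:2610.12763.
\bibitem[E]{E} K. Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.
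\bibitem[EH]{EH} K. Ecker and G. Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. 105 (1991).
\bibitem[FZ]{FZ} C. Fermanian Kammerer and H. Zaag, \emph{Boundedness up to blow-up of the difference between two solutions to a semilinear heat equation}, Nonlinearity 13 (2000).
\bibitem[GW]{GW} Zhou Gang and S. Wang, \emph{Precise asymptotics near a generic $\Sp^1\times\R^3$ singularity of mean curvature flow}, arXiv, April 2019.
\bibitem[H]{H} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).
\bibitem[I]{I} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).
\bibitem[MZ]{MZ} F. Merle and H. Zaag, \emph{Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$}, Duke Math. J. 86 (1997).
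\bibitem[NZ]{NZ} V. T. Nguyen and H. Zaag, \emph{Finite degrees of freedom for the refined blow-up profile of the semilinear heat equation}, arXiv:1509.03520.
\bibitem[St]{St} A. Stone, \emph{A density function and the structure of singularities of the mean curvature flow}, Calc. Var. Partial Differential Equations 2 (1994).
\bibitem[SWX]{SWX} A. Sun, Z. Wang and J. Xue, \emph{Passing through nondegenerate singularities in mean curvature flows}, arXiv:2501.16678.
\bibitem[SX]{SX} A. Sun and J. Xue, \emph{Generic mean curvature flows with cylindrical singularities I: the normal forms and nondegeneracy}, arXiv:2210.00419.
\bibitem[Sz]{Sz} G. Sz\'ekelyhidi, \emph{Mean convex flows with surgery}, arXiv:2606.00964.
\bibitem[W]{W} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005).
\end{thebibliography}

\end{document}
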